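\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sect}[1]{\vspace{0.6cm}\centerline{\Large #1}\vspace{0.4cm}}

\begin{document}

\centerline{\Large Periods of Uniquely Ergodic Foliations}
\centerline{\Large on surfaces of higher genus}

\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\it Abstract. We determine which real cohomology classes on a closed surface of genus $g\geq 2$ are represented by a foliation $\re\omega=0$, with $\omega$ holomorphic, that has no saddle connections. The only exceptions are the classes induced from the 2-torus by a map of degree $0$ or $\pm1$. Every other class carries such a foliation which has simple saddles and is uniquely ergodic. No Diophantine condition is needed. The result includes the classes with zero Sah--Arnoux--Fathi invariant, which arise for hyperplane sections of periodic surfaces and for which minimality is expected to be exceptional. The foliations are limits of sums of $g$ tori. The main step reconstructs a sum of two tori so that a definite part of one passes into the other, whatever their continued fractions are.}

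\vspace{0.5cm}

{\bf Introduction}. On the 2-torus the periods decide everything. A class with two rationally independent periods contains one form with constant coefficients, and the leaves of this form are equidistributed by the Kronecker--Weyl theorem. On a surface $S$ of genus $g\geq2$, every complex structure supplies its own representative $\re\omega$ of a given class $c\in H^1(S,\R)$, and the resulting foliations can be very different. Novikov \cite{N05} asked what should replace the straight line flow in this setting. In Hamiltonian language, $c$ is the collection of periods of a multivalued Hamiltonian, to which we may add any single-valued function.

{\bf Question: Which periods admit a foliation that has no saddle connections and only one invariant measure?}

Almost all periods do, by the theorem of Masur \cite{M82} and Veech \cite{V82}. This says nothing about a given class, and the classes met in applications are far from generic. For a Fermi surface in the 3-torus, all periods are integer combinations of the three components of the magnetic field, and the Sah--Arnoux--Fathi invariant
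$$\mathrm{SAF}(c)=\sum_{i=1}^g c(a_i)\wedge c(b_i)\in \R\wedge_{\Q}\R$$
vanishes. Here $a_i,b_i$ is a canonical basis of cycles. Zorich \cite{Z84} and Dynnikov \cite{D99} showed that the generic foliation then breaks up into cylinders and pieces of genus one. Dynnikov and Skripchenko \cite{DS} conjecture that minimality is unstable, and has probability zero, in every rational linear family with zero invariant.

For complex periods there is a classical answer. Haupt's theorem \cite{H}, reproved by Kapovich \cite{Kap}, says that $\chi\in H^1(S,\mathbb C)$ is the class of a nonzero holomorphic form for some complex structure if and only if $\int\re\chi\wedge\im\chi>0$ and $\chi$ is not induced from a flat torus by a map of degree one. We prove its counterpart for foliations.

{\bf Definitions}

a. The {\bf period group} of $c$ is $\Gamma=c(H_1(S,\Z))\subset\R$. Its rank is denoted by $r$.

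b. If $r=2$, write $c=\gamma_1u+\gamma_2v$, where $\gamma_1,\gamma_2$ is a basis of $\Gamma$ and $u,v\in H^1(S,\Z)$. The {\bf degree} of $c$ is $d=|\int_S u\wedge v|$.

c. The class $c$ is {\bf admissible} if $r\geq3$, or if $r=2$ and $d\geq2$. Equivalently, $c$ is not induced from the 2-torus by a map of degree $0$ or $\pm1$.

\vspace{0.2cm}
{\bf Main Theorem.} {\it Let $S$ be a closed oriented surface of genus $g\geq2$ and let $c\in H^1(S,\R)$. The following are equivalent.

1. The class $c$ is admissible.

2. For some complex structure, $c$ is the class of $\re\omega$, where $\omega\neq0$ is holomorphic and the foliation $\re\omega=0$ has no saddle connections.

3. There is a form as in 2 whose zeros are simple and whose foliation is uniquely ergodic.}
\vspace{0.2cm}

The theorem is the union of Theorems 1 and 2 below. Section 5 gives its consequences for complex periods and for periodic surfaces.

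\begin{rem}\rm
The new part is the case $r\geq3$. Classes of rank two were studied by Boshernitzan \cite{B}, by McMullen \cite{McM} and in \cite[Section 5.1]{DS}; in particular the case $d=0$ was known to be impossible. We treat rank two for completeness. Minimal examples with zero invariant go back to Arnoux and Yoccoz \cite{AY}. Closely related constructions with three periods appear in \cite{L,D99,SIA}. We know of no earlier result covering all periods in all genera.

The decomposition into slit tori and the three-street picture are taken from \cite{N05}. Producing a new splitting from an old one is a device of Masur and Smillie \cite{MS} and of Cheung and Masur \cite{CM}. They vary the direction on a fixed surface and exchange very little area, in order to destroy ergodicity. Here the direction and the periods are fixed, and we must exchange a definite amount of area. That this is always possible is the content of Lemma 4.

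Our theorem is an existence theorem. It does not settle the conjectures of \cite{DS}, or Novikov's conjecture on the dimension of the set of chaotic directions.
\end{rem}

\sect{Section 1. The Case of Two Periods.}

We use the flat metric $|\omega|$. The leaves of $\re\omega=0$ are vertical lines, and the flow runs upward with unit speed. A foliation without saddle connections is minimal \cite{Ke}.

\begin{thm} The Main Theorem holds for $r\leq2$.
\end{thm}

This follows from the next two lemmas.

\begin{lem} If $r\leq2$ and the foliation has no saddle connections, then $r=2$ and $d\geq2$.
\end{lem}

Proof. If $r\leq1$, all leaves are compact. So $r=2$. Let $T$ be the first return map to a horizontal interval $I=[0,\ell)$, taken right-continuous. It is a minimal interval exchange of the form
$$T(y)=y+\gamma_1u(y)+\gamma_2v(y).$$
Up to a common sign, $u(y)$ and $v(y)$ are the values of $u$ and $v$ on the trajectory from $y$ to $T(y)$ closed along $I$. The integral of these cycles over $I$ is Poincar\'e dual to $\pm c$. Hence
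\begin{equation}\label{flux}
\Big|\int_I u(y)\,dy\Big|=|\gamma_2|\,d .
\end{equation}

Fix $x\in\R$. A point $y=x+\gamma_1k+\gamma_2l$ of $I$ is said to have {\bf level} $k$. Each level contains at most $N$ points, with $N$ independent of $x$, and $T$ changes the level by the bounded amount $u(y)$. Since there are no periodic points, the number of times an orbit crosses a given half-integer value of the level is uniformly bounded.

We claim that the changes of level along orbit segments are bounded from below or bounded from above. Suppose not. By minimality, the itinerary of any given segment occurs in every sufficiently long segment. Take a segment that crosses some half-integer $m$ times, the first and last crossings being downward. There are arbitrarily long segments that begin at their lowest level and end at their highest one. Such a segment contains a copy of the given itinerary. It therefore crosses some half-integer at least $m+2$ times, the first and last crossings being upward. Repeating this with the directions interchanged makes the number of crossings unbounded, a contradiction.

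After changing the signs of $u$ and $\gamma_1$ if necessary, the changes of level are bounded from below. Each level is visited at most $N$ times, so along every orbit the level goes from $-\infty$ to $+\infty$. Thus the number $\nu(x)$ of orbits in $(x+\Gamma)\cap I$ equals the algebraic number of steps of $T$ crossing the value $1/2$.

The first description shows that $\nu$ is $\Gamma$-invariant. The second shows that it is a right-continuous step function. So $\nu$ is constant. As $x$ runs over $[0,|\gamma_2|)$, every $y\in I$ appears exactly once at each level. Therefore $|\gamma_2|\nu=\int_Iu(y)\,dy$, and $\nu=d$ by (\ref{flux}).

A saddle has at least two incoming separatrices. Their last intersections with $I$ lie in one coset of $\Gamma$. They belong to different orbits of $T$, because an orbit that has passed a saddle follows an outgoing separatrix and never meets a saddle again. Hence $d\geq2$. The lemma is proved.

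\begin{lem} If $r=2$ and $d\geq2$, then statement 3 of the Main Theorem holds.
\end{lem}

Proof. Choose a real combination $c'$ of $u$ and $v$ with $\int c\wedge c'>0$. The periods of $c+ic'$ form a lattice $\Lambda$ with no nonzero vertical vector. By Haupt's theorem this class is realized by a branched covering of $\mathbb C/\Lambda$ of degree $d$. After a small deformation the covering has $2g-2$ simple branch points with distinct images. These images can be varied freely in an open set.

For almost every choice, their real coordinates are distinct modulo $\Gamma$, and then there are no vertical saddle connections.

Apply the maps $G_t(x,y)=(e^tx,e^{-t}y)$. The shortest vector of $G_t\Lambda$ changes infinitely often as $t\to+\infty$. So there are times $t_n\to+\infty$ at which its length is at least a constant $s>0$. The maps $G_t$ preserve area. Hence the set of choices for which two branch values are $\varepsilon$-close at time $t_n$ has measure at most $C\varepsilon^2$, with $C$ independent of $n$.

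It follows that for almost every choice there is an $\varepsilon>0$ such that the branch values are $\varepsilon$-separated at infinitely many times $t_n$. At these times all saddle connections have length at least $\min(\varepsilon,s)$, so the Teichm\"uller geodesic returns to a compact set. By Masur's criterion \cite{M92}, a minimal vertical foliation with this property is uniquely ergodic. The lemma is proved.

\sect{Section 2. Sums of Tori. Time Averages.}

From now on $r\geq3$. Cut two flat surfaces along straight slits of the same length and direction, and glue the sides crosswise. The slit becomes a pair of saddle connections joining two simple zeros.

{\bf Definition}. A flat surface with real periods $c$ is {\bf split} if it is obtained from flat tori $E_1,\dots,E_g$ by $g-1$ such gluings along disjoint vertical slits, arranged in a tree, and if the following hold.

(S1) The real periods of $E_i$ span a two-dimensional rational subspace $L_i\subset\R$, and the subspaces $L_i$ are pairwise distinct.

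(S2) The integral of $\re\omega$ between ends of two different slits does not belong to $\Gamma$.

For $i\neq j$ the real periods of $E_i$ that lie in $L_j$ form a cyclic group. Consequently,
\begin{equation}\label{small}
\mbox{sufficiently small nonzero real periods of $E_i$ do not lie in $L_j$.}
\end{equation}

The Appendix constructs a split surface $(S,\omega)$ of area 1. For each zero $z$ take a smooth function $\rho_z$ equal to 1 near $z$ and to 0 near the other zeros. For $h=(h_z)$ in a small open cube $B\subset\R^{2g-2}$ around the origin, put
$$\omega_h=\omega+\sum_z h_z\,d\rho_z .$$
This form is closed and equals $\omega$ near the zeros. Elsewhere it satisfies $\re\omega_h\wedge\im\omega_h>0$. So it is holomorphic for a new complex structure and defines a flat surface $X_h$. The absolute periods and the area do not depend on $h$. The period of a path from $z$ to $z'$ changes by $h_{z'}-h_z$. We call $h$ split if $X_h$ is split.

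A {\bf vertical path} moves upward along leaves with unit speed; at a zero it may continue along either outgoing separatrix. If $h_n\to h$, any sequence of vertical paths of bounded length in $X_{h_n}$ has a subsequence converging uniformly to a vertical path in $X_h$. Indeed, the flat metrics are uniformly equivalent, the flows coincide near the zeros, and the vector fields converge away from the zeros.

For a continuous function $\varphi$ on $S$ define
$$M_h(\varphi)=\inf_{t>0}\ \frac1t\max_{p}\int_0^t\varphi(p(s))\,ds,\qquad
D_h(\varphi)=M_h(\varphi)-\int_{X_h}\varphi ,$$
where $p$ runs over the vertical paths of length $t$ in $X_h$. By subadditivity the infimum is also the limit as $t\to\infty$. Area is invariant, so $D_h(\varphi)\geq0$.

\begin{lem}
a. The function $h\mapsto D_h(\varphi)$ is upper semicontinuous. The set of $h$ for which $X_h$ has no vertical saddle connection of length at most $N$ is open.

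b. Let $h$ be split. Then the only vertical saddle connections are the sides of the slits. The average of $\varphi$ along a vertical path in the closure of $E_i$ tends uniformly to the mean of $\varphi$ over $E_i$ as the length grows. The number $M_h(\varphi)$ is the largest of these $g$ means.
\end{lem}

Proof. Part a follows from the compactness of vertical paths.

For part b, the vertical direction is irrational in each torus by (S1). A separatrix leaving the upper end of a slit never returns to this slit, and by (S2) it meets no other slit. So a vertical path runs along at most one slit, and the rest of it consists of at most two straight segments in the tori. On each torus $\varphi$ is bounded and continuous off the slits. Weyl's theorem applies to such functions, uniformly in the starting point. The lemma is proved.

\sect{Section 3. Reconstruction of a Slit.}

We recall the three-street picture, that is, the three gap theorem. Let $E$ be a flat torus of area $A$ with irrational vertical direction. Let $J\subset E$ be a horizontal segment with coordinate $x\in[0,\delta]$, where $\delta$ is small. The first return map to $J$ is
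\begin{equation}\label{streets}
x\mapsto\left\{\begin{array}{ll}
x+a, & 0<x<\delta-a,\\
x+a-b,\quad & \delta-a<x<b,\\
x-b, & b<x<\delta .
\end{array}\right.
\end{equation}
Here $a,b$ is a basis of the real periods of $E$, and $\max(a,b)<\delta\leq a+b$. We call $a$ the positive and $b$ the negative {\bf return at width} $\delta$. The {\bf height} of a return is the return time on its street. Heights tend to infinity as $\delta\to0$.

The same map is obtained if $J$ is slanted, with horizontal extent $\delta$ and a fixed vertical extent $\lambda$. For small $\delta$, the lifts of $J$ meeting one vertical line are far apart, so they are crossed in the same order. The return times change by at most $\lambda$.

As $\delta$ decreases, the pair $(a,b)$ runs through the subtractive Euclidean algorithm. The successive remainders $e_0>e_1>\dots$ are called {\bf principal returns}. Their signs alternate, and $e_{k-1}\geq e_k+e_{k+1}$. Let $w>e$ be consecutive principal returns with heights $Q'<Q$. Then:

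(R1) $e$ is a return at every width $\delta\in(e,w+e]$.

(R2) If $j\geq0$ and $w-je>0$, then $w-je$ is a return at every width $\delta\in(w-je,\,w-je+e]$. It has the sign of $w$ and height $Q'+jQ$.

(R3) $(w-je)Q+e(Q'+jQ)=A$. In particular, $A/2<wQ<A$.

\begin{lem} Let $E_1,E_2$ be two of the tori of a split surface. There are arbitrarily small $\delta>0$ with the following property. The returns $b_1$ of $E_1$ and $b_2$ of $E_2$ at width $\delta$, of one common sign, satisfy
$$\delta=n(b_1+b_2),\qquad \frac1{16}\leq\frac{n\,b_1q_2}{A_2}\leq\frac78$$
for some integer $n\geq1$. Here $q_2$ is the height of $b_2$ and $A_2$ is the area of $E_2$.
\end{lem}

Proof. Rescale the heights so that $A_2=1$, and write $\beta=nb_1q_2$. The letters $w>e$ will denote consecutive principal returns of $E_2$, with heights $Q'<Q$. The letters $F>f$ will denote consecutive principal returns of $E_1$. By (\ref{small}), small returns of the two tori never coincide. In every case below $\delta\leq2w$, and $w$ can be taken arbitrarily small.

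{\bf Case 1}: $e<f<3w/4$ holds for infinitely many triples $w,e,f$. Given such $w,e$, take for $f$ the largest principal return of $E_1$ below $3w/4$. Then
$$e<f<3w/4\leq F .$$

Suppose that $f$ and $e$ have the same sign. Let $n\geq1$ be the largest integer with $n(f+e)\leq 3w/4+e$, and put $\delta=n(f+e)$. Then $\delta\leq F+f$ and $\delta\leq w+e$. By (R1) we may take $b_1=f$ and $b_2=e$. We have $nf\leq3w/4$ and $nf>\delta/2>3w/16$. By (R3), $3/32<\beta<3/4$.

Suppose that they have opposite signs, so that $F$ has the sign of $e$. Let $b_1$ be the first of the numbers $F,F-f,F-2f,\dots$ that is less than $7w/8$. Then $b_1>w/8$. Put $b_2=e$, $n=1$ and $\delta=b_1+e$. Since $e<f$, rule (R2) shows that $b_1$ is a return at this width. Rule (R1) shows the same for $e$. Here $\beta=b_1Q$ lies between $1/16$ and $7/8$.

{\bf Case 2}: every sufficiently small principal return of $E_1$ lies in an interval $[3e_k/4,e_k)$, where $e_k$ is a principal return of $E_2$. This is what remains if Case 1 fails.

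Take such a return and the corresponding $k$. If $e_k\leq2e_{k-1}/3$, put $e=e_k$. Otherwise put $e=e_{k-1}$; in that event $e_{k-2}\geq e_{k-1}+e_k>5e/3$. Either way $e\leq2w/3$, and $E_1$ has a principal return in $[e/2,e)$. Let $f$ be the largest one. Its predecessor $F$ exceeds $e$ and lies in some $[3e_l/4,e_l)$, so $e_l\geq w$. We have obtained
$$e/2\leq f<e\leq2w/3,\qquad F\geq3w/4 .$$

Suppose that $f$ and $e$ have the same sign. Let $n\geq1$ be the largest integer with $n(f+e)\leq\min(F+f,w+e)$. Put $\delta=n(f+e)$, $b_1=f$ and $b_2=e$; these are returns by (R1). We have $nf<\delta/2\leq5w/6$ and $nf\geq\delta/3>w/8$. Hence $1/16<\beta<5/6$.

Suppose that they have opposite signs. Since $e\leq2w/3$, there is a $j\geq1$ with $w/3\leq je\leq2w/3$. Put $b_1=f$, $b_2=w-je$, $n=1$ and $\delta=b_1+b_2$. Then $b_1$ is a return by (R1), because $b_2\leq F$. Also $b_2$ is a return by (R2), because $f<e$. Its height is $q_2=Q'+jQ$. By (R3),
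$$\beta=fq_2\geq\frac{jeQ}2>\frac1{12},\qquad 1-\beta>1-eq_2=b_2Q>\frac16 .$$
The lemma is proved.

\vspace{0.2cm}
Fix a continuous function $\psi$ on $S$. For a torus $E$ of a split surface, write $I(E)$ for the integral of $\psi$ over $E$.

\begin{lem} Let $h$ be split, let $\sigma$ be a slit joining $E_1$ and $E_2$, and let $\varepsilon>0$. There is a split $h'$ with $|h'-h|<\varepsilon$ and the following properties.

a. The tori $E_1,E_2$ are replaced by tori $E_1',E_2'$, joined along a slit longer than $1/\varepsilon$. The other tori persist, and the other slits persist with the same lengths.

b. For some $\alpha\in[0,1]$ and $\beta\in[1/20,19/20]$, the equalities
$$I(E_1')=(1-\alpha)I(E_1)+\beta I(E_2),\qquad I(E_2')=\alpha I(E_1)+(1-\beta)I(E_2)$$
hold with errors less than $\varepsilon$. The other integrals $I(E_j)$ change by less than $\varepsilon$.
\end{lem}

Proof. Take a small $\delta=n(b_1+b_2)$ from Lemma 4. We treat negative returns; for positive ones, replace $x$ by $\delta-x$ throughout. Let $a_i$ be the positive return of $E_i$ at width $\delta$. By (\ref{small}) we have $b_1\notin L_2$ and $b_2\notin L_1$. Hence $\delta\notin L_1\cup L_2$, and $\delta<a_i+b_i$.

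Obtain $h'$ by adding $\delta$ to the coordinate of one end of $\sigma$. The sides of all slits persist as saddle connections of $X_{h'}$, close to the old ones. They cut $X_{h'}$ into tori with the same lattices as before. The slit $\sigma$ becomes a slanted segment $J=[0,\delta]$, and the other slits remain vertical. Since $\delta\in\Gamma$, condition (S2) is preserved.

For the moment sew up the other slits, and consider the genus two surface $Y$ formed by $E_1$ and $E_2$. It contains two copies $J_1,J_2$ of $J$, where trajectories enter $E_i$ through $J_i$. The flow carries $J_1$ to $J_2$ by the map (\ref{streets}) of $E_1$, and $J_2$ to $J_1$ by that of $E_2$.

{\bf Step 1: The new slit.} Two separatrices leave the right end of $J$, one into each torus. At successive crossings of $J$ they move to the left by $b_1$ and $b_2$ alternately. Since $\delta=n(b_1+b_2)$, each of them reaches the left end of $J$ after $2n$ steps. They cannot meet an end of $J$ earlier, because $\delta\notin L_1\cup L_2$.

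So we have two vertical saddle connections. Each is homologous to $-J+n(\ell_1+\ell_2)$, where $\ell_i$ is the closed curve in $E_i$ corresponding to the return $b_i$. They therefore have equal lengths, and together they separate $Y$. At both ends they make angles $2\pi$. Cutting along them and regluing each part gives two closed flat surfaces without cone points, that is, two tori.

By (S2), the new connections miss the other slits. Thus $X_{h'}$ is again a sum of $g$ tori along vertical slits. The length of the new slit tends to infinity as $\delta\to0$.

{\bf Step 2: The new tori.} Put $s=b_1+b_2$. The new connections cut each $J_i$ into $n$ intervals of length $b_1$ and $n$ intervals of length $b_2$. The first family consists of
$$[js,\ js+b_1]\subset J_1,\qquad [js+b_2,\ (j+1)s]\subset J_2,\qquad 0\leq j<n .$$
The flow permutes these intervals cyclically. All steps are translations by $-b_1$ or $-b_2$, except that $[0,b_1]\subset J_1$ goes onto $[\delta-b_1,\delta]\subset J_2$ through the other two streets of $E_1$. The second family behaves in the same way. Each family lies in one new torus, and together they sweep out $Y$. Let $E_1'$ be the torus containing the first family, and $E_2'$ the other one.

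The first return map to $[0,b_1]\subset J_1$ has the two translations
$$a_1-nb_2-(n-1)b_1\qquad\mbox{and}\qquad a_1-nb_2-nb_1 .$$
Both occur, since $a_1<\delta<a_1+b_1$, and both are real periods of $E_1'$. The numbers $b_1$ and $a_1-nb_2$ are rationally independent, since $b_2\notin L_1$. So they span $L_1'$. Likewise $b_2$ and $a_2-nb_1$ span $L_2'$.

By (\ref{small}), $b_1,b_2\notin L_j$ for $j\geq3$, so the new subspaces differ from all these $L_j$. If $L_1'=L_2'$, this subspace contains $b_1$, $b_2$ and $a_1$. It then equals $L_1$ and contains $b_2$, which is impossible. So (S1) holds, and $h'$ is split.

{\bf Step 3: The integrals.} The part of $E_1'$ lying in $E_2$ consists of $n$ strips of width $b_1$ in the negative street of $E_2$. Its area is $nb_1q_2+O(\delta)$. Define $\beta$ as its share of the area of $E_2$. By Lemma 4, $\beta\in[1/20,19/20]$ for small $\delta$. Define $\alpha$ as the share of the area of $E_1$ that lies in $E_2'$.

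Each of the four sets $E_i'\cap E_j$ is a union of vertical segments whose lengths tend to infinity as $\delta\to0$. Cut these segments into pieces of a fixed large length. As $\delta\to0$, the pieces accumulate on vertical paths of $X_h$ in the closure of $E_j$. By Lemma 3b, the average of $\psi$ along each segment tends uniformly to the mean of $\psi$ over $E_j$ in $X_h$. Integrating over the segments gives the two equalities in b. The other integrals vary continuously with $\delta$. The lemma is proved.

\sect{Section 4. The Case of Three or More Periods.}

Put $\theta=20^{1-g}/(2g)$.

\begin{lem} Let $h$ be split and let $\varphi$ be continuous. Arbitrarily close to $h$ there are split $h'$ whose slits are all arbitrarily long. If $D_h(\varphi)>0$, we may also require
$$D_{h'}(\varphi)\leq(1-\theta)D_h(\varphi).$$
\end{lem}

Proof. Write $M=M_h(\varphi)$, $D=D_h(\varphi)$ and $\psi=M-\varphi$. By Lemma 3b, the integrals $I(E_i)$ are nonnegative. Their sum is $D$. Mark a torus with $I(E_i)\geq D/g$.

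While an unmarked torus remains, choose a slit joining a marked torus $E_2$ to an unmarked torus $E_1$. Apply Lemma 5 and mark both new tori. Each step increases the number of marked tori by one, so there are $g-1$ steps. A slit that has been replaced joins marked tori from then on and is not chosen again. Hence every slit is replaced exactly once.

At each step both new tori receive at least $1/20$ of $I(E_2)$, up to the errors in Lemma 5. At the end, therefore, every torus $E'$ satisfies
$$I(E')\geq 20^{1-g}D/g-O(\varepsilon)=2\theta D-O(\varepsilon).$$
If $D>0$, this is positive for small $\varepsilon$. The area of $E'$ is at most 1, so the mean of $\varphi$ over $E'$ is at most $M-2\theta D+O(\varepsilon)$. Now use Lemma 3b and the continuity of $\int_{X_h}\varphi$ in $h$. The lemma is proved.

\begin{thm} Every class $c$ of rank $r\geq3$ is the class of a uniquely ergodic foliation $\re\omega=0$ with simple saddles and no saddle connections.
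\end{thm}

Proof. Let $K$ be the closure in $B$ of the set of split parameters. It is nonempty and locally compact. For a continuous $\varphi$ and an integer $N\geq1$, let $U(\varphi,N)$ be the set of $h\in K$ such that $D_h(\varphi)<1/N$ and $X_h$ has no vertical saddle connection of length at most $N$.

This set is open in $K$ by Lemma 3a. It is also dense. Indeed, starting from any split parameter, finitely many arbitrarily small applications of Lemma 6 give $D_h(\varphi)<1/N$. One more application preserves this inequality, by Lemma 3a, and makes all slits longer than $N$. By Lemma 3b there are no other vertical saddle connections.

By Baire's theorem, some $h$ belongs to $U(\varphi,N)$ for all $N$ and all $\varphi$ in a countable dense subset of $C(S)$. The surface $X_h$ has no vertical saddle connections. Since $D_h$ is continuous in $\varphi$, it vanishes on all of $C(S)$. Applying this to $\varphi$ and $-\varphi$, we see that the time averages of every continuous function converge uniformly to its integral over $X_h$. So area is the only invariant probability measure. The zeros of $\omega_h$ are simple, and the class of $\re\omega_h$ is $c$. The theorem is proved, and with it the Main Theorem.

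\sect{Section 5. Complex Periods. Periodic Surfaces.}

The first consequence refines Haupt's theorem. We use Theorem 1.1 of Minsky and Weiss \cite{MW}. It states that a class in $H^1(S,\Sigma;\R)$, where $\Sigma$ is the set of saddles, is represented by a transverse measured foliation of the same type if and only if, up to sign, it is positive on all cycles carried by the given foliation.

\begin{cor} Let $c$ be admissible. There is a uniquely ergodic foliation without saddle connections that serves for all imaginary parts: for every $c'\in H^1(S,\R)$ with $\int c\wedge c'>0$, it is the vertical foliation of a holomorphic form with simple zeros and periods $c+ic'$.
\end{cor}

Proof. Take the foliation of the Main Theorem. The cycles it carries are the positive multiples of one absolute cycle, Poincar\'e dual to $\pm c$. So any lift of $c'$ to $H^1(S,\Sigma;\R)$ is represented by a transverse measured foliation. The two foliations define the required form. The inequality $\int c\wedge c'>0$ gives it the correct orientation. The corollary is proved.

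\begin{cor} Let $\Gamma\subset\R$ be any finitely generated group of rank $r\geq3$. In every genus $g\geq r$ there is a uniquely ergodic foliation without saddle connections whose period group is $\Gamma$ and whose Sah--Arnoux--Fathi invariant is zero.
\end{cor}

Proof. Let the numbers $c(a_i)$ generate $\Gamma$, put $c(b_i)=0$, and apply Theorem 2. The corollary is proved.

\vspace{0.2cm}
Now consider a smooth map $f:S\to T^n$ and a constant 1-form $H$ on $T^n$. The leaves of $f^*H=0$ are the sections of the corresponding $n$-periodic surface by parallel hyperplanes.

\begin{cor} If the class of $f^*H$ has rank at least 3, then $f$ is homotopic to a smooth map whose hyperplane sections form a uniquely ergodic foliation with simple saddles and no saddle connections. If $f$ is homologous to zero, these sections have zero mean drift in $\R^n$.
\end{cor}

Proof. By Theorem 2, $f^*H+d\phi=\re\omega$ for a suitable form $\omega$ and a smooth function $\phi$. Replace $f$ by $f+\phi\,\xi$, where $\xi\in\R^n$ and $H(\xi)=1$. The mean drift is the image of the asymptotic cycle in $H_1(T^n,\R)$. Up to sign it equals the contraction of $H$ with $f_*[S]$, which vanishes if $f_*[S]=0$. The corollary is proved.

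\vspace{0.2cm}
{\bf Conclusion}. For null-homologous periodic surfaces, no arithmetic condition on a direction with three or more independent periods excludes chaotic sections, in any homotopy class. We do not claim that the surfaces in Corollary 3 are embedded, as Fermi surfaces in $T^3$ are.

{\bf Problem}: Does every class of rank at least 3 also carry a foliation without saddle connections that is not uniquely ergodic?

\sect{Appendix. Existence of a Split Surface.}

Let $r\geq3$, and regard $c$ as a rational linear map $H_1(S,\Q)\to\Gamma\otimes\Q$. Condition (S1) asks for a canonical basis such that $c$ has rank 2 on each plane $\langle a_i,b_i\rangle$ and rank at least 3 on each space $\langle a_i,b_i,a_j,b_j\rangle$, $i\neq j$.

Each of these finitely many conditions defines a Zariski open subset of the variety of canonical bases, which is a copy of $Sp(2g)$. Each subset is nonempty. Indeed, a generic plane in $H_1(S,\Q)$ is symplectic and has a two-dimensional image. A generic four-dimensional subspace is symplectic and has an image of dimension at least 3. A canonical basis of a symplectic subspace extends to one of the whole space. The group $Sp(2g)$ is irreducible and $Sp(2g,\Z)$ is Zariski dense in it. Hence some integral canonical basis satisfies all the conditions.

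For this basis choose flat tori $E_i$ whose positively oriented lattice bases have real parts $c(a_i),c(b_i)$. Scale the imaginary parts so that the total area is 1. Join $E_i$ to $E_{i+1}$ along short disjoint vertical slits. The group $\Gamma$ is countable, so generic horizontal positions of the slits satisfy (S2). Every integral symplectic matrix is induced by a diffeomorphism. We may therefore identify the resulting surface with $S$ so that the lattice bases become the cycles $a_i,b_i$. This is a split surface with real periods $c$.

\begin{thebibliography}{99}

\bibitem{N05} S.~P.~Novikov. Topology of foliations given by the real part of holomorphic 1-forms. arXiv:math/0501338 (2005).

\bibitem{M82} H.~Masur. Interval exchange transformations and measured foliations. Ann. of Math., v 115, pp 169--200 (1982).

\bibitem{V82} W.~A.~Veech. Gauss measures for transformations on the space of interval exchange maps. Ann. of Math., v 115, pp 201--242 (1982).

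\bibitem{Z84} A.~Zorich. A problem of Novikov on the semiclassical motion of an electron in a uniform almost rational magnetic field. Russian Math. Surveys, v 39, n 5, pp 287--288 (1984).

\bibitem{D99} I.~Dynnikov. The geometry of stability regions in Novikov's problem on the semiclassical motion of an electron. Russian Math. Surveys, v 54, pp 21--59 (1999).

\bibitem{DS} I.~Dynnikov, A.~Skripchenko. Minimality of interval exchange transformations with restrictions. J. Mod. Dyn., v 11, pp 219--248 (2017).

\bibitem{H} O.~Haupt. Ein Satz \"uber die Abelschen Integrale 1. Gattung. Math. Z., v 6, pp 219--237 (1920).

\bibitem{Kap} M.~Kapovich. Periods of abelian differentials and dynamics. arXiv:1710.11234.

\bibitem{B} M.~Boshernitzan. Rank two interval exchange transformations. Ergodic Theory Dynam. Systems, v 8, pp 379--394 (1988).

\bibitem{McM} C.~McMullen. Cascades in the dynamics of measured foliations. Ann. Sci. \'Ec. Norm. Sup\'er., v 48, pp 1--39 (2015).

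\bibitem{AY} P.~Arnoux, J.-C.~Yoccoz. Construction de diff\'eomorphismes pseudo-Anosov. C. R. Acad. Sci. Paris, v 292, pp 75--78 (1981).

\bibitem{L} G.~Levitt. La dynamique des pseudogroupes de rotations. Invent. Math., v 113, pp 633--670 (1993).

\bibitem{SIA} H.~Suzuki, S.~Ito, K.~Aihara. Double rotations. Discrete Contin. Dyn. Syst., v 13, pp 515--532 (2005).

\bibitem{MS} H.~Masur, J.~Smillie. Hausdorff dimension of sets of nonergodic measured foliations. Ann. of Math., v 134, pp 455--543 (1991).

\bibitem{CM} Y.~Cheung, H.~Masur. Minimal non-ergodic directions on genus-2 translation surfaces. Ergodic Theory Dynam. Systems, v 26, pp 341--351 (2006).

\bibitem{Ke} M.~Keane. Interval exchange transformations. Math. Z., v 141, pp 25--31 (1975).

\bibitem{M92} H.~Masur. Hausdorff dimension of the set of nonergodic foliations of a quadratic differential. Duke Math. J., v 66, pp 387--442 (1992).

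\bibitem{MW} Y.~Minsky, B.~Weiss. Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges. Ann. Sci. \'Ec. Norm. Sup\'er., v 47, pp 245--284 (2014).

\end{thebibliography}

\end{document}
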